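\documentclass[11pt]{article}
\usepackage{amssymb,latexsym,amsmath}
\def\R{\mathbb R}
\newcommand{\prfe}{\hspace*{\fill}$\Box$\smallskip}
\newcommand{\vv}{\langle v\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\sloppy

\title{Rotating collisionless equilibria of any redshift\\ and arbitrarily large mass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Stationary, axially symmetric, asymptotically flat solutions of the Einstein-Vlasov system with compact support and positive total angular momentum are constructed without a smallness assumption. For a fixed energy profile, both the maximal redshift and the mass can be prescribed, provided the mass exceeds those of the static spherical states with that profile and redshift. The proof uses degree theory. It rests on an estimate of all metric coefficients in terms of the redshift alone.
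\end{abstract}

\section{Introduction}

Static, spherically symmetric clusters of collisionless matter exist at every central redshift \cite{RR}. Once the dependence of the distribution function on the particle energy is chosen, the redshift limits the mass of such a cluster. Rotation should allow much more mass to be supported. For fluids, equilibria beyond the static mass limit are called supramassive and have long been computed numerically \cite{CST}. Strongly relativistic, rapidly rotating collisionless equilibria have been computed in \cite{AAL1,AAL2}.

Rigorous results cover a much smaller range. Andr\'easson, Kunze, and Rein \cite{AKR2}, building on \cite{AKR1}, obtained the first rotating solutions of the Einstein-Vlasov system. These are perturbations of a spherical Newtonian state which satisfies a non-degeneracy condition, so their redshift and their rotation are small. The same holds for the charged solutions of Thaller \cite{Th} and for the fluid bodies in \cite{Hei,Mak}. Jabiri \cite{Jab} constructed small amounts of Vlasov matter around a Kerr black hole. The survey \cite[Sect.~3.1]{AA} poses the problem of going beyond perturbations of known solutions. Here we remove both smallness restrictions of \cite{AKR2}, as well as the non-degeneracy condition.

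We set $G=c=1$ and use the metric of Bardeen \cite{Bard},
\begin{equation}\label{metric}
ds^2=-e^{2\nu}dt^2+e^{2\mu}(d\rho^2+dz^2)+\rho^2B^2e^{-2\nu}(d\varphi-\omega\,dt)^2 .
\end{equation}
The functions $\nu,\mu,B,\omega$ depend on $\rho\ge0$ and $z\in\R$, and
\begin{equation}\label{bc}
\nu,\ \mu,\ \omega,\ B-1\to0\ \mbox{at infinity},\qquad \nu+\mu=\ln B\ \mbox{for}\ \rho=0 .
\end{equation}
The {\em redshift} $Z$ of the spacetime is defined by
\[
\kappa:=\ln(1+Z)=-\min\nu .
\]
This is the largest redshift of light with zero angular momentum which an observer with zero angular momentum sends to infinity. In spherical symmetry it is the central redshift.

The particles have unit rest mass. Their distribution function $f$ on the mass shell must be constant along geodesics, and the Einstein equations must hold with the energy momentum tensor induced by $f$. The particle energy $E$ and the angular momentum $L$ about the axis are conserved, so the first requirement is met by
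\begin{equation}\label{ansatz}
f=\phi\left(1-\frac{E+h(\lambda,L)}{E_0}\right).
\end{equation}
The profile $\phi$ and the function $h$ are given, $E_0$ is a cut-off energy, and $\lambda\ge0$ measures the rotation. For $\lambda=0$ we have $h=0$.

\begin{theorem}\label{intro}
Fix a profile $\phi$ as in Section~\ref{setup}, for example the King profile or a polytrope with exponent $0<k<3/2$. Let $Z>0$ be arbitrary, and let $M_0(Z)$ be the largest mass of a static, spherically symmetric solution with $f=\phi(1-E/E_0)$ and redshift $Z$. Then for every $M>M_0(Z)$ the Einstein-Vlasov system has a regular, asymptotically flat solution of the form (\ref{metric}), (\ref{ansatz}) with compactly supported matter, redshift $Z$, ADM mass $M$, and positive total angular momentum.
\end{theorem}

We keep the redshift fixed and continue from the spherical states at $\lambda=0$ by the Leray-Schauder degree. Global continuation was applied to rotating Newtonian stars and galaxies by Strauss and Wu \cite{SW1,SW2}. Such arguments usually end with a list of ways in which the branch might degenerate. The main work below is to show that only one occurs, namely that the mass becomes infinite. In particular, the metric cannot degenerate, the matter cannot spread to infinity, and the body cannot break into pieces which drift apart. The branch also cannot return to a non-spherical static state, by a theorem of Masood-ul-Alam \cite{M}. From \cite{AKR2} we take the device of reading the equations for $B$ and $\omega$ as equations on $\R^4$ and $\R^5$.

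Section~\ref{setup} contains the precise result and Section~\ref{outline} the logical structure of its proof. Sections~\ref{matter}--\ref{field} deal with the matter terms, the fixed point problem, and the full field equations. The a priori estimates follow in Sections~\ref{bounds} and~\ref{compact}, and the degree is computed in Section~\ref{degree}.

\section{Set-up and the precise result}\label{setup}

We abbreviate
\[
N=e^\nu,\quad \beta=\ln B,\quad W=\rho B,\quad R=W/N,\quad \xi=\nu+\mu,\quad a=-\ln E_0 .
\]
Let $v\in\R^3$ be the momentum in the orthonormal frame of the zero angular momentum observers, with $v_3$ in the $\varphi$ direction, and let $\vv=\sqrt{1+|v|^2}$. Then $L=Rv_3$ and $E=N\vv+\omega L$.

\smallskip\noindent{\bf Conditions on $\phi$ and $h$.}
\begin{itemize}
\item[($\phi$)] $\phi:\R\to[0,\infty[$ is locally H\"older continuous and non-decreasing, and $\phi(\eta)=0$ for $\eta\le0$. For some $0<k<3/2$ the quotient $\phi(\eta)/\eta^k$ has a finite positive limit as $\eta\searrow0$. We put $n=k+3/2$.
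\item[($h$)] $h\in C^2([0,\infty[\times\R)$, $h\ge0$, $-\lambda\le\partial_Lh\le0$, and $\partial_Lh=-\lambda$ for $L\le0$. There is a continuous function $\ell$ with $h(\lambda,L)=0$ for $L\ge\ell(\lambda)$. For each $L$, $h(\lambda,L)\to\infty$ as $\lambda\to\infty$.
\end{itemize}
Examples are $\phi=(e^\eta-1)_+$, $\phi=\eta_+^k$, and $h=\lambda H(L-\lambda)$, where $H$ is smooth and convex with $H'=-1$ on $]-\infty,0]$ and $H=0$ on $[1,\infty[$. Particles with small $L$ are then distributed as in rigid rotation with angular velocity $\lambda$, and those with large $L$ as in the static model.

The non-zero frame components of the energy momentum tensor are
\[
\epsilon=\int\vv f\,dv,\quad p=\int\frac{v_1^2}{\vv}f\,dv=\int\frac{v_2^2}{\vv}f\,dv,\quad p_3=\int\frac{v_3^2}{\vv}f\,dv,\quad j=\int v_3f\,dv .
\]
They satisfy
\begin{equation}\label{energycond}
p,\,p_3\ge0,\qquad 2p+p_3\le\epsilon,\qquad |j|\le\epsilon .
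\end{equation}

A function of $(\rho,z)$ is also regarded as an axially symmetric function on $\R^d$, $d=3,4,5$. The divergence and the Laplacian on $\R^d$ are written $\nabla_d\cdot$ and $\Delta_d$, while $\nabla\cdot$ and $\Delta_2$ refer to the $(\rho,z)$ half plane. The Newton potential $\Gamma_dg$ is the decaying solution of $-\Delta_du=g$. Four combinations of the Einstein equations form the {\em reduced system} \cite{Bard,BGSM}
\begin{align}
\nabla_3\cdot(B\nabla\nu)&=\sigma:=4\pi Be^{2\mu}(\epsilon+2p+p_3)+\tfrac12BN^{-2}R^2|\nabla\omega|^2,\label{nu}\\
\Delta_4B&=qB,\qquad q:=16\pi e^{2\mu}p,\label{B}\\
-\nabla_5\cdot(B^3N^{-4}\nabla\omega)&=16\pi e^{2\mu}B^2N^{-2}j/\rho,\label{om}\\
\Delta_2\xi&=S:=8\pi e^{2\mu}p_3+\tfrac34N^{-2}R^2|\nabla\omega|^2-|\nabla\nu|^2 .\label{xi}
\end{align}
Put $\zeta=\rho+iz$, $\partial_\zeta=\frac12(\partial_\rho-i\partial_z)$, and $\Theta=W^3N^{-4}$. The two remaining Einstein equations, $G_{\rho\rho}=G_{zz}$ and $G_{\rho z}=0$, say that
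\begin{equation}\label{Q}
Q:=W_{\zeta\zeta}-2W_\zeta\xi_\zeta+2W\nu_\zeta^2-\tfrac12\Theta\,\omega_\zeta^2=0 .
\end{equation}

Let $|g|_s=\sup(1+|x|)^s|g(x)|$. The Banach space ${\cal X}$ consists of all $u=(\nu,\beta,\omega,\xi)\in C^1(\R^3)^3\times C(\R^3)$ which are axially symmetric and even in $z$, and for which
\[
\|u\|=|\nu|_{3/4}+|\nabla\nu|_{7/4}+|\beta|_{3/2}+|\nabla\beta|_{5/2}+|\omega|_{5/2}+|\nabla\omega|_{7/2}+|\xi|_{1/2}<\infty .
\]

\begin{definition}
An {\em equilibrium} is a point $(u,a,\lambda)\in{\cal X}\times]0,\infty[\times[0,\infty[$ with $0\le\omega\le\lambda$ which satisfies (\ref{bc}) and solves (\ref{nu})--(\ref{xi}) weakly, with $f$ given by (\ref{ansatz}). Its mass is $M=\frac1{4\pi}\int_{\R^3}\sigma$.
\end{definition}

The static, spherically symmetric solutions with $f=\phi(1-E/E_0)$, written in isotropic coordinates, are equilibria with $\lambda=0$. We call them {\em spherical states}. Those with redshift $Z$ form a non-empty compact set by Lemma~\ref{sph}, so $M_0(Z)$ is well defined.

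\begin{theorem}\label{main}
Assume $(\phi)$ and $(h)$, and let $Z>0$.
\begin{itemize}
\item[(i)] Every equilibrium with redshift $Z$ defines an asymptotically flat $C^2$ metric on $\R\times\R^3$ which together with $f$ solves the full Einstein-Vlasov system. The support of $f$ is compact in $(x,v)$, and $M$ is the ADM mass. The total angular momentum is positive if $\lambda>0$.
\item[(ii)] For each $M_*$ the equilibria with redshift $Z$ and mass at most $M_*$ form a compact set.
\item[(iii)] For each $M>M_0(Z)$ there is an equilibrium with $\lambda>0$, redshift $Z$, and mass $M$.
\item[(iv)] There is a connected set of equilibria with redshift $Z$ which contains a spherical state and on which the mass is unbounded.
\end{itemize}
\end{theorem}

\noindent{\bf Remarks.}
\begin{itemize}
\item[(a)] The large masses do not come from the scaling symmetry of the system. A change of the length scale multiplies $\phi$ by a constant, whereas $\phi$ is fixed here. The ratio $M/M_0(Z)$ is scale invariant, and it takes every value in $]1,\infty[$.
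\item[(b)] The distribution function is continuous and constant along geodesics. It is $C^1$ if $\phi\in C^1(\R)$.
\item[(c)] The ansatz differs from the product ansatz of \cite{AKR2}, which near the Newtonian limit also admits some exponents $k\ge3/2$. The condition $k<3/2$ is the one under which \cite{RR} obtains finite radius at every redshift.
\item[(d)] The numbers $\lambda$ and $E_0$ are determined along with the solution. We do not show that $\lambda$ is unbounded along the branch. The proof allows ergoregions but does not decide whether they occur.
\end{itemize}

We now formulate the fixed point problem. Fix a radius $D>0$. Given $(u,a,\lambda)\in{\cal X}\times\R\times[0,\infty[$, we compute $\epsilon,p,p_3,j$ with $\omega$ replaced by $\min(\max(\omega,0),\lambda)$, and we set them equal to zero for $|x|\ge D$. With these matter terms let
\begin{align*}
G_1&=-\Gamma_3\left[\sigma/B-\nabla\beta\cdot\nabla\nu\right],\\
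G_2&=-\Gamma_4\left[q-|\nabla\beta|^2\right],\\
G_3&=\Gamma_5\left[16\pi e^{2\mu}Nj/R+(3\nabla\beta-4\nabla\nu)\cdot\nabla\omega\right].
\end{align*}
Let $G_4$ be the decaying solution of $\Delta_2G_4=S$ in the half plane with $G_4=G_2$ on the axis. With $G=(G_1,\dots,G_4)$ we define
\[
{\cal F}(u,a;\lambda)=\bigl(u-G(u,a;\lambda),\ \kappa+\inf\nu\bigr)\in{\cal X}\times\R .
\]

\section{Outline of the proof}\label{outline}

\noindent{\em Step 1.}\\
The map ${\cal F}$ is a compact perturbation of the identity and depends continuously on $\lambda$; see Lemma~\ref{welldef}.

\smallskip\noindent{\em Step 2.}\\
A zero of ${\cal F}$ which satisfies
\begin{equation}\label{inactive}
\inf_{|x|\ge D}\nu\ge-a
\end{equation}
is an equilibrium with redshift $Z$. Conversely, each such equilibrium with (\ref{inactive}) is a zero; see Lemma~\ref{zeros}. Part (i) of Theorem~\ref{main} is proved in Section~\ref{field}.

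\smallskip\noindent{\em Step 3.}\\
The set ${\cal S}^M$ of equilibria with redshift $Z$ and mass at most $M$ is compact. For $D$ large, (\ref{inactive}) holds strictly on ${\cal S}^M$. This is Proposition~\ref{comp}, and it contains part (ii).

\smallskip\noindent{\em Step 4.}\\
Every equilibrium with $\lambda=0$ and $Z>0$ is a spherical state. For $D$ large, the spherical states with redshift $Z$ form an isolated set of zeros of ${\cal F}(\cdot\,;0)$ with total degree $\pm1$. This is shown in Section~\ref{degree}.

\smallskip\noindent{\em Step 5.}\\
Let $M>M_0(Z)$, and take $D$ as in Steps 3 and 4. Let $A_0$ and $A_1$ be the subsets of ${\cal S}^M$ on which $\lambda=0$ and on which the mass equals $M$, respectively. They are compact, and they are disjoint by Step 4. We claim that a connected subset of ${\cal S}^M$ meets both.

If not, Whyburn's lemma \cite[Ch.~I]{Why} splits ${\cal S}^M$ into disjoint compact sets $K_0\supset A_0$ and $K_1\supset A_1$. On $K_0$ the inequality (\ref{inactive}) is strict and the mass is less than $M$. Both conditions are open. Hence $K_0$ has a bounded open neighborhood ${\cal V}$ in ${\cal X}\times\R\times[0,\infty[$ whose closure contains no zeros of ${\cal F}$ outside $K_0$. By the homotopy invariance of the degree \cite{Dei}, the degree of ${\cal F}(\cdot\,;\lambda)$ on the slice ${\cal V}_\lambda$ does not depend on $\lambda$. It is $\pm1$ for $\lambda=0$, while ${\cal V}_\lambda$ is empty for large $\lambda$. This contradiction proves the claim, and with it part (iii).

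For part (iv), take $M_i\to\infty$ and corresponding continua $C_i$, which contain spherical states $s_i$. Along a subsequence, $s_i\to s$. For fixed $M>M_0(Z)$ and large $i$, the component of $C_i\cap{\cal S}^M$ through $s_i$ reaches the mass $M$. A subsequence of these components converges in the Hausdorff metric to a continuum which contains $s$ and reaches the mass $M$. The union of these continua over $M$ is the desired set.

\section{Properties of the matter terms}\label{matter}

We consider the matter terms as functions of $N>0$, $R\ge0$, $E_0>0$, $\lambda\ge0$, and $\omega\in[0,\lambda]$. By $(h)$,
\begin{equation}\label{shift}
\omega L+h(\lambda,L)\ge h(\lambda,L_+)\ge0,\qquad\mbox{hence}\qquad f\le\phi(1-N\vv/E_0).
\end{equation}
Thus there is no matter where $N\ge E_0$, and the momenta are bounded even in an ergoregion.

\begin{lemma}\label{matterlem}
\begin{itemize}
\item[(a)] The functions $\epsilon,p,p_3,j/R$ are continuous, and locally H\"older continuous in $(N,R,\omega)$.
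\item[(b)] $|j|\le C\lambda R$ and $j\ge-C\omega R$, where $C$ depends only on $\phi$ and on positive upper and lower bounds for $N$ and $E_0$.
\item[(c)] If $\omega=\lambda$, then $j\le0$. If $\omega=0$, then $j\ge0$, with strict inequality when $\lambda,R,\epsilon>0$.
\item[(d)] For $R>0$ the function $p$ is $C^1$ in $(N,R,\omega)$, and
\begin{equation}\label{hydro}
dp=-(\epsilon+p)\,d\nu+(p_3-p)\,\frac{dR}R-\frac RN\,j\,d\omega .
\end{equation}
\end{itemize}
\end{lemma}
{\bf Proof.} For $\epsilon,p,p_3$, assertion (a) follows from $(\phi)$ and (\ref{shift}). Write $s=v_3$ and $y(s)=1-(\omega Rs+h(\lambda,Rs))/E_0$, and let
\[
I(y,s)=\int_{\R^2}\phi\Bigl(y-\frac{N\vv}{E_0}\Bigr)dv_1dv_2=\frac{2\pi E_0^2}{N^2}\int_{-\infty}^{y-N\sqrt{1+s^2}/E_0}(y-\eta)\phi(\eta)\,d\eta .
\]
The derivative $\partial_yI$ is locally H\"older continuous and non-negative, and it is positive where $I>0$. We have
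\begin{align*}
j&=\int_0^\infty s\,\bigl[I(y(s),s)-I(y(-s),s)\bigr]\,ds\\
&=-\frac R{E_0}\int_0^\infty s^2\int_{-1}^1\bigl(\omega+\partial_Lh(\lambda,\tau Rs)\bigr)\,\partial_yI(y(\tau s),s)\,d\tau\,ds .
\end{align*}
The second formula gives the rest of (a), part (b), and the signs in (c). If $\omega=0$ and $\lambda,R>0$, then $y(s)>y(-s)$ for $s>0$, and the first formula gives the strict inequality.

For (d), write $f=F(E,L)$ and $\Psi(E,L)=\int_E^\infty F(E',L)\,dE'$. Integration by parts in $v_1$ yields
\[
p=\frac1{NR}\int\Psi\Bigl(N\sqrt{1+v_1^2+v_2^2+L^2/R^2}+\omega L,\,L\Bigr)dv_1\,dv_2\,dL .
\]
Differentiating under the integral gives (\ref{hydro}). \prfe

\section{${\cal F}$ is well defined and $G$ is compact}

Let $\Gamma_H$ denote the Green operator of $-\Delta_2$ in the half plane with Dirichlet condition.

\begin{lemma}\label{kernel}
If $g\ge0$ is axially symmetric, then $\Gamma_Hg\le\Gamma_3g$ and $\rho\,\Gamma_5(g/\rho)\le\Gamma_3g$.
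\end{lemma}
{\bf Proof.} Let $\delta^2=\rho^2+\rho'^2-2\rho\rho'\cos\theta+(z-z')^2$. With respect to $d\rho'dz'$, the kernels of $\Gamma_3$, $\Gamma_H$, and $\rho\,\Gamma_5\rho^{-1}$ are
\[
\frac1{2\pi}\int_0^\pi\frac{\rho'}{\delta}\,d\theta,\qquad\frac1{2\pi}\int_0^\pi\frac{\rho\rho'\sin\theta}{\delta^2}\,d\theta,\qquad\frac1{2\pi}\int_0^\pi\frac{\rho\rho'^2\sin^2\theta}{\delta^3}\,d\theta .
\]
Both $\rho\sin\theta$ and $\rho'\sin\theta$ are at most $\delta$. \prfe

\begin{lemma}\label{welldef}
The map $G:{\cal X}\times\R\times[0,\infty[\to{\cal X}$ is continuous and maps bounded sets to relatively compact ones.
\end{lemma}
{\bf Proof.} If $s>d$ and $|g|_s<\infty$, then
\[
|\Gamma_dg|_{d-2}+|\nabla\Gamma_dg|_{d-1}\le C|g|_s,
\]
and $\nabla\Gamma_dg$ is locally H\"older continuous with a corresponding bound; cf.\ the proof of \cite[Lemma~5.1]{AKR2}. By Lemma~\ref{matterlem} and the definition of ${\cal X}$, the sources of $G_1,G_2,G_3$ are continuous and bounded on bounded sets in the norms $|\cdot|_{17/4}$, $|\cdot|_5$, $|\cdot|_{21/4}$. The same holds for $S$ in $|\cdot|_{7/2}$.

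The function $G_4$ is the Poisson integral of $G_2(0,\cdot)$ minus $\Gamma_HS$. By Lemma~\ref{kernel}, $|G_4|_1$ is bounded, and $G_4$ is locally H\"older continuous up to the axis. All these decay rates are strictly better than those in the norm of ${\cal X}$, so the Arzel\`a-Ascoli theorem gives compactness. \prfe

\begin{lemma}\label{zeros}
The zeros of ${\cal F}$ with (\ref{inactive}) are exactly the equilibria with redshift $Z$ which satisfy (\ref{inactive}).
\end{lemma}
{\bf Proof.} A zero solves (\ref{nu})--(\ref{xi}) with the modified matter terms. By Lemma~\ref{matterlem}(c), the right hand side of (\ref{om}) is non-negative where $\omega<0$ and non-positive where $\omega>\lambda$. The maximum principle on $\R^5$ gives $0\le\omega\le\lambda$. By (\ref{shift}) and (\ref{inactive}), the cut-off at $|x|=D$ has no effect either. Since $\sigma\ge0$ and $\inf\nu=-\kappa$, we have $\nu<0$ everywhere, and (\ref{inactive}) implies $a>0$. The converse follows from the uniqueness of decaying solutions of the linear equations. \prfe

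\section{The remaining field equations hold}\label{field}

\noindent{\bf Proof of Theorem~\ref{main}(i).} Since $E_0<1$ and $N\to1$, the support of $f$ is compact. By Lemma~\ref{matterlem}(a) and Schauder theory, $\nu,B,\omega$ are $C^{2,\alpha}$ for some $\alpha>0$, and $\xi$ is $C^{2,\alpha}$ on the closed half plane.

For $\rho>0$ we have, in the sense of distributions,
\begin{align*}
4\partial_{\bar\zeta}Q={}&(\Delta_2W)_\zeta-2\xi_\zeta\Delta_2W-2W_\zeta\Bigl(\Delta_2\xi+|\nabla\nu|^2-\frac{3\Theta}{4W}|\nabla\omega|^2\Bigr)\\
&+4\nu_\zeta\Bigl(\nabla\cdot(W\nabla\nu)-\frac12\Theta|\nabla\omega|^2\Bigr)-\omega_\zeta\nabla\cdot(\Theta\nabla\omega).
\end{align*}
The reduced system gives $\Delta_2W=qW$, $\nabla\cdot(W\nabla\nu)=\rho\sigma$, and $\nabla\cdot(\Theta\nabla\omega)=-16\pi e^{2\mu}R^2j$. Hence
\[
4\partial_{\bar\zeta}Q=16\pi We^{2\mu}\Bigl[p_\zeta+(\epsilon+p)\nu_\zeta+(p-p_3)\frac{R_\zeta}R+\frac RN\,j\,\omega_\zeta\Bigr],
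\]
which vanishes by (\ref{hydro}). So $Q$ is holomorphic. On the axis,
\[
Q=-\tfrac12B\xi_\rho+\tfrac i2(B\xi_z-B_z)=-\tfrac12B\xi_\rho
\]
is real, by (\ref{bc}). At infinity $Q\to0$, because $B$ is harmonic on $\R^4$ outside a ball and $\nabla\xi\to0$ by gradient estimates up to the boundary. Schwarz reflection and Liouville's theorem give $Q=0$. Thus all Einstein equations hold, and $\xi_\rho=0$ on the axis.

The spatial metric equals $B^2N^{-2}[\,|dx|^2+g\,(d\rho^2+dz^2)]$, where $g=e^{2(\xi-\beta)}-1$ is $C^{2,\alpha}$ and $g=g_\rho=0$ on the axis. Taylor expansion in $\rho$ shows that the functions $g\,x_ix_j/\rho^2$, $i,j=1,2$, are $C^2$. Hence the metric is $C^2$ in Cartesian coordinates.

In vacuum $W$ is harmonic. Wherever in addition $\nabla W\neq0$, equation (\ref{Q}) becomes
\begin{equation}\label{first}
\partial_\zeta\bigl(\xi-\ln|\nabla W|\bigr)=\frac{W\nu_\zeta^2-\frac14\Theta\,\omega_\zeta^2}{W_\zeta}.
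\end{equation}
The potential representations and (\ref{first}) give
\[
\nu=-\frac M{|x|}+O(|x|^{-2}),\qquad \beta,\,\xi=O(|x|^{-2}),\qquad\omega=\frac{2J}{|x|^3}+o(|x|^{-3}),
\]
with corresponding decay of the derivatives. So $M$ is the ADM mass and $J$ the total angular momentum.

Let $\lambda>0$. Matter is present, since otherwise $\omega=0$ and then $\nu=0$. Hence $\omega\not\equiv0$ by (\ref{om}) and Lemma~\ref{matterlem}(c). The right hand side of (\ref{om}) is at least $-C\omega$ by Lemma~\ref{matterlem}(b), so $\omega>0$ by the strong maximum principle. Outside the matter we compare $\omega$ with the Green function of the operator in (\ref{om}), which is comparable to $|x|^{-3}$ by \cite{LSW}. This gives $J>0$. \prfe

\section{The redshift controls the metric}\label{bounds}

The next estimate uses only the reduced system and (\ref{energycond}). It does not involve the ansatz, the mass, or the size of the body. We write $B_s(x)$ for balls and $\sigma(A)=\int_A\sigma\,dx$ for $A\subset\R^3$.

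\begin{proposition}\label{red}
There are constants $c,C>0$, depending only on $\kappa$, such that every equilibrium with $\nu\ge-\kappa$ satisfies
\[
c\le B\le1,\qquad|\mu|\le C,\qquad c\,\Gamma_3\sigma\le|\nu|\le C\,\Gamma_3\sigma,\qquad\rho\,\omega\le C|\nu| .
\]
\end{proposition}

The essential point is the lower bound on $B$, without which (\ref{nu}) is not uniformly elliptic. We first establish a weaker property.

\begin{lemma}\label{weight}
The measure $B\,dx$ on $\R^3$ is doubling and satisfies the $L^2$ Poincar\'e inequality, with constants depending only on $\kappa$. Moreover, for $r>0$ and $z_0\in\R$,
\begin{equation}\label{carl}
B(\rho,z)\le CB(r,z_0)\qquad\mbox{if}\ |(\rho,z-z_0)|\le r,
\end{equation}
and the values of $B$ on any disc with center $(r,z_0)$ and radius $r/2$ are comparable.
\end{lemma}
{\bf Proof.} By (\ref{energycond}) we have $\sigma\ge qB$. Therefore
\[
\Delta_2W=qW\ge0,\qquad\nabla\cdot(N\nabla R)=\Delta_2W-\nabla\cdot(W\nabla\nu)=\rho\,(qB-\sigma)\le0 .
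\]
Since $e^{-\kappa}\le N\le1$, the functions $W$ and $R$ are comparable, and $R$ is a positive supersolution of a uniformly elliptic equation in the half plane. The mean value inequality for $W$ and the weak Harnack inequality for $R$ \cite[Thm.~8.18]{GT} prove the last assertion.

By chaining such discs, $W(\rho,z)\le C(r/\rho)^mW(r,z_0)$ on the half disc of radius $4r$ about $(0,z_0)$, where $m=m(\kappa)$. Extended by zero, $W$ is subharmonic on $\R^2$. The local maximum principle \cite[Thm.~9.20]{GT} with exponent $1/(2m)$ gives $W\le CW(r,z_0)$ on the half disc of radius $2r$. Since $B=W/\rho$ is subharmonic on $\R^4$, its supremum on the half disc of radius $r$ is at most $Cr^{-4}\int W\rho\,d\rho\,dz$, the integral being taken over the half disc of radius $2r$. This is (\ref{carl}).

On balls whose distance from the axis is large compared with their radius, $B$ is comparable to a constant. Any other ball lies in a cylinder $\{\rho<2r,\ |z-z_0|<r\}$ of comparable size. On this cylinder $B\le CB(r,z_0)$, and $B\ge cB(r,z_0)$ on a fixed fraction of the ball. This proves doubling.

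On the part $A=\{r<\rho<2r\}$ of the cylinder, $B$ is comparable to a constant, so the Poincar\'e inequality holds on $A$. By (\ref{carl}), $W(\rho,z)\le CW(s,z)$ for $\rho\le s$. Integrating along radial segments, we find for $g\in C^1$ and fixed $\varphi,z$ that
\[
\int_0^r|g(\rho)-g(\rho+r)|^2\,W(\rho)\,d\rho\le Cr^2\int_0^{2r}|\partial_\rho g|^2\,W\,d\rho .
\]
Together with $W(\rho,z)\le CW(\rho+r,z)$, this extends the Poincar\'e inequality from $A$ to the cylinder. The resulting inequality on balls has an enlarged ball on its right hand side, which for a doubling measure is equivalent to the usual form \cite[Ch.~5]{SC}. \prfe

\noindent{\bf Proof of Proposition~\ref{red}.} The maximum principle gives $B\le1$ and $\nu\le0$. Doubling and the Poincar\'e inequality imply Gaussian heat kernel bounds \cite[Ch.~5]{SC}, \cite{St}. Integrated in time, these show that the Green function of $-\nabla_3\cdot(B\nabla\,\cdot\,)$ satisfies
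\[
{\cal G}(x,y)\ge c\int_{|x-y|}^\infty\frac{s\,ds}{\int_{B_s(x)}B},
\]
where $c$ depends only on the constants in Lemma~\ref{weight}. Let $x=(0,0,z_0)$ and $b(s)=B(s,z_0)$. By (\ref{nu}) and (\ref{carl}),
\begin{equation}\label{dini}
\kappa\ge|\nu(x)|\ge c\int_0^\infty\frac{\sigma(B_s(x))}{s^2\,b(s)}\,ds .
\end{equation}
Let $\bar B(s)$ be the mean of $B$ over the sphere of radius $s$ about the same axis point in $\R^4$. Then $\bar B(s)\ge c\,b(s)$ by Lemma~\ref{weight}. By (\ref{B}) and $qB\le\sigma$,
\[
\bar B'(s)=\frac2{\pi s^3}\int_{|(\rho,z-z_0)|<s}qB\rho^2\,d\rho\,dz\le\frac{\sigma(B_s(x))}{\pi^2s^2}.
\]
We divide by $\bar B$, integrate from $0$ to $\infty$, and use (\ref{dini}). This gives $-\ln B(0,z_0)\le C$. By (\ref{carl}), $B\ge c$ everywhere.

Now (\ref{nu}) and (\ref{om}) are uniformly elliptic, so their Green functions are comparable to those of the Laplacian \cite{LSW}. This proves the estimate for $\nu$. Since $e^{2\mu}|j|\le C\sigma$, Lemma~\ref{kernel} yields
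\[
\rho\,\omega\le C\rho\,\Gamma_5(\sigma/\rho)\le C\,\Gamma_3\sigma\le C|\nu| .
\]
Next, $\nabla_3\cdot(B\nabla N)=N(\sigma+B|\nabla\nu|^2)$, so $\Gamma_3|\nabla\nu|^2\le C(1-N)\le C$. Finally $|S|\le C(\sigma+|\nabla\nu|^2)$, and Lemma~\ref{kernel} gives $|\xi|\le\sup|\beta|+\Gamma_3|S|\le C$. \prfe

\section{Compactness at bounded mass}\label{compact}

\begin{proposition}\label{comp}
The set ${\cal S}^M$ is compact, and (\ref{inactive}) holds strictly on it for all large $D$.
\end{proposition}

In this section constants may depend on $\kappa,M,\phi,h$, but not on the element of ${\cal S}^M$. Since matter is present, $0<a<\kappa$. By (\ref{shift}) and Proposition~\ref{red}, the matter terms are bounded and $|L|\le C\rho$ on the support of $f$. By (\ref{shift}), $h(\lambda,C\rho)\le1$ on that support. Hence
\begin{equation}\label{hole}
\mbox{the matter lies in }\{\rho\ge\rho_\lambda\},\quad\mbox{where }\rho_\lambda\to\infty\mbox{ as }\lambda\to\infty .
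\end{equation}
We claim that, uniformly in $\lambda$,
\begin{equation}\label{jom}
|j|\le C\min(1,\rho),\qquad(1+\rho)\,\omega\le C .
\end{equation}
For bounded $\lambda$ this follows from Lemma~\ref{matterlem}(b), from $\omega\le\lambda$, and from $\rho\,\omega\le C$. For large $\lambda$ the cylinder $\{\rho\le1\}$ contains no matter, and we apply the maximum principle to $\omega$ there.

\begin{lemma}\label{grad}
For some $\alpha>0$, the functions $B$, $\nu$, and $(1+\rho(x_0))\,\omega$ are bounded in $C^{1,\alpha}(B_1(x_0))$, uniformly in $x_0$. In particular, $\sigma\le C$.
\end{lemma}
{\bf Proof.} The right hand side of (\ref{B}) is bounded, which gives the claim for $B$. Let $g=(1+\rho(x_0))\,\omega$. By (\ref{jom}), near $x_0$ in $\R^5$ the function $g$ is a bounded solution of a uniformly elliptic equation with bounded right hand side. The De Giorgi-Nash theorem and Caccioppoli's inequality give $\int_{B_s(y)}|\nabla g|^2\le Cs^{3+2\alpha}$ for small balls in $\R^5$. Treating the cases $\rho(y)\le2s$ and $\rho(y)>2s$ separately, we obtain $\int_{B_s(y)}\rho^2|\nabla\omega|^2\le Cs^{1+2\alpha}$ for small balls in $\R^3$.

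Hence $\sigma(B_s(y))\le Cs^{1+2\alpha}$, and (\ref{nu}) gives a H\"older bound for $\nu$. The coefficient in (\ref{om}) is then H\"older continuous, so $g$ is bounded in $C^{1,\alpha}$, possibly with a smaller $\alpha$. Thus $\sigma$ is bounded, and the claim for $\nu$ follows. \prfe

The vacuum equations are invariant under the dilation of $x$ by $1/d$ combined with $\omega\mapsto d\,\omega$. So the lemma also holds, after rescaling, inside any matter-free ball of radius $d$ on which $(d+\rho)\,\omega\le C$.

\begin{lemma}\label{cover}
For $t>0$ there are $r_t,c_t>0$ such that $\sigma(B_{r_t}(x))\ge c_t$ whenever $|\nu(x)|\ge t$. The set $\{|\nu|\ge t\}$ is covered by a bounded number of balls of bounded radius. These are centered on the axis, and each has $\sigma$-measure at least $c_t$.
\end{lemma}
{\bf Proof.} Since $\sigma\le C$ and $\int\sigma\le4\pi M$,
\[
|\nu(x)|\le C\,\Gamma_3\sigma(x)\le C\,\sigma(B_r(x))^{2/3}+C/r .
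\]
Taking $r$ large gives the first assertion. The number of disjoint balls with measure at least $c_t$ is bounded. Rotating $B_{r_t}(x)$ about the axis therefore shows that $\rho(x)$ is bounded. A maximal disjoint family of such balls, suitably enlarged, gives the covering. \prfe

Let $x_0$ be a point with $\nu(x_0)=-\kappa$, and let $z_0$ be its height. By Lemma~\ref{cover},
\begin{equation}\label{core}
\rho(x_0)\le C,\qquad\sigma(B_{r_\kappa}(x_0))\ge c .
\end{equation}

\begin{lemma}\label{lam}
On ${\cal S}^M$ we have $\lambda\le C$ and $a\ge c$.
\end{lemma}
{\bf Proof.} By (\ref{hole}) and the Green function bound for (\ref{om}), $\omega\le CM/\rho_\lambda^2$ for $\rho\le\rho_\lambda/2$. For large $\lambda$ the ball in (\ref{core}) contains no matter, and interior estimates show that $\nabla\omega\to0$ on it as $\lambda\to\infty$. Then $\sigma\to0$ on this ball, contrary to (\ref{core}). So $\lambda\le C$.

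For large $r$, (\ref{core}) implies $|\nu|\ge c_1/r$ on
\[
A_r=\{r/4\le\rho\le r/2,\ |z-z_0|\le r/2\}.
\]
Suppose that $a\le c_1/(2r)$. Then $N/E_0\le e^{-|\nu|/2}\le1-c_2|\nu|$ on $A_r$. Consider momenta with $|v|\le\theta r^{-1/2}$ and $v_3\ge\theta r^{-1/2}/2$, where $\theta>0$ is small and fixed. For these, $L\ge c\,\theta r^{1/2}\ge\ell(\lambda)$ if $r$ is large, so $h=0$. Moreover,
\[
\vv-1\le C\theta^2|\nu|,\qquad\omega L\le C\theta r^{-1/2}|\nu| .
\]
The argument of $\phi$ in (\ref{ansatz}) is thus at least $c/r$. It follows that $\epsilon\ge c\,r^{-k-3/2}$ on $A_r$, and $M\ge c\,r^{3/2-k}$. Since $k<3/2$, this fails for a sufficiently large fixed $r$. Hence $a>c_1/(2r)$ for that $r$. \prfe

\begin{lemma}\label{supp}
The matter of all equilibria in ${\cal S}^M$ lies in one fixed ball.
\end{lemma}
{\bf Proof.} The matter lies in $\{|\nu|\ge a\}$. By Lemmas~\ref{cover} and~\ref{lam}, it is covered by a bounded number of balls of bounded radius, with centers $x_i$ on the axis and $\sigma$-measure at least $c$. We may take this family to be symmetric in $z$.

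Let $d(x)=\min_i|x-x_i|$. The Green function bounds for (\ref{B}) and (\ref{om}) give $1-B\le Cd^{-2}$ and $\omega\le Cd^{-3}$. For large $d$, the rescaled Lemma~\ref{grad} permits interior Schauder estimates on the scale $d$. We obtain successively
\begin{equation}\label{decay}
|\nabla B|\le Cd^{-3},\quad|\nabla\omega|\le Cd^{-4},\quad\sigma\le Cd^{-6},\quad|\nu|\le Cd^{-1},\quad|\nabla\nu|\le Cd^{-2}.
\end{equation}

Suppose that $s=\max_i|x_i|\to\infty$ along a sequence of equilibria. Along a subsequence the points $x_i/s$ converge. Let $y_1,\dots,y_m$ be the distinct limits; by symmetry $m\ge2$. The functions $s\,\nu(sx)$ converge locally in $C^1$ away from these points. By (\ref{decay}) the limit is harmonic and has the form
\[
U(x)=-\sum_{i=1}^m\frac{m_i}{|x-y_i|}.
\]
The flux through a small sphere about $y_i$ shows that $m_i>0$.

Choose $z_*$ strictly between the heights of two neighboring points $y_i$. On the half line $z=sz_*$ we have $d\ge c(s+\rho)$, there is no matter, and $W_\zeta=\frac12+O(d^{-2})$. The function $\xi-\ln|\nabla W|$ vanishes on the axis and at infinity. So the real part of (\ref{first}) has integral zero along this half line. We multiply this identity by $s^2$ and pass to the limit, using (\ref{decay}) and dominated convergence. The $\omega$ term contributes $O(s^{-2})$, and we find
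\[
\int_0^\infty\rho\,(U_\rho^2-U_z^2)(\rho,z_*)\,d\rho=0 .
\]
Let $t_i$ be $z_*$ minus the height of $y_i$, and let $r_i=\sqrt{\rho^2+t_i^2}$. The integrand is $\sum_{i,l}m_im_l\,\rho\,(\rho^2-t_it_l)/(r_ir_l)^3$. The terms with $i=l$ have integral zero. For the others we use
\[
\frac{d}{d\rho}\,\frac{\rho^2+t_it_l}{r_ir_l}=(t_i-t_l)^2\,\frac{\rho\,(\rho^2-t_it_l)}{r_i^3r_l^3}.
\]
The integral therefore equals
\[
4\sum_{t_i>0>t_l}\frac{m_im_l}{|y_i-y_l|^2}>0,
\]
which is the classical force formula of Bach and Weyl \cite{BW}. This is a contradiction. \prfe

\noindent{\bf Proof of Proposition~\ref{comp}.} By Lemma~\ref{supp}, the estimates (\ref{decay}) hold with $d$ replaced by $|x|$. Together with Lemma~\ref{grad} and the representation of $\xi$ used in Lemma~\ref{welldef}, they bound $u$ in ${\cal X}$. Since $a\ge c$, (\ref{inactive}) holds strictly for all large $D$. Thus ${\cal S}^M$ is a bounded set of zeros of ${\cal F}$, and it is relatively compact by Lemma~\ref{welldef}. It is closed by Lemma~\ref{zeros} and the continuity of the mass. \prfe

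\section{The degree at $\lambda=0$}\label{degree}

We use the following form of the theorem of Masood-ul-Alam. For isotropic Vlasov matter at low pressure, spherical symmetry is also proved in \cite{HT}.

\begin{theorem}[\cite{M}]\label{mua}
Consider a static, asymptotically flat solution of the Einstein-Euler system on $\R\times\R^3$ with lapse $N$. Let the fluid fill a bounded region $\{N<E_0\}$ on whose boundary the pressure vanishes. Let the equation of state $\epsilon=\epsilon(p)\ge0$ be non-decreasing and $C^1$ for $p>0$. Then the solution is spherically symmetric.
\end{theorem}

\begin{lemma}\label{static}
Every equilibrium with $\lambda=0$ and $Z>0$ is a spherical state.
\end{lemma}
{\bf Proof.} Here $\omega=0$, $j=0$, and $p=p_3$. The quantities $\epsilon$ and $p$ are non-decreasing $C^1$ functions of $\vartheta=\ln(E_0/N)$, and $dp/d\vartheta=\epsilon+p>0$ for $\vartheta>0$. So Theorem~\ref{mua} applies.

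The Killing field $\partial_\varphi$ preserves $N$ and therefore generates rotations about an axis through the center. Both $(\rho,z)$ and the isotropic cylindrical coordinates are isothermal on the meridian half plane. The transition map is an angle-preserving bijection of the half plane which fixes infinity, so it is affine. By (\ref{bc}) and the evenness in $z$, it is the identity up to a reflection. \prfe

To compute the degree we let $\kappa$ tend to zero. We use the rescaled variables
\[
(\hat\nu,\hat\beta,\hat\omega,\hat\xi)(x)=\bigl(\kappa^{-1}\nu,\ \kappa^{-1}\beta,\ \kappa^{-(n+1)/2}\omega,\ \kappa^{-1}\xi\bigr)(\kappa^{(1-n)/2}x),\qquad\hat a=a/\kappa,
\]
and take $D=\kappa^{(1-n)/2}\hat D$ with $\hat D$ fixed. This linear change of variables conjugates ${\cal F}(\cdot\,;0)$ to a map $\hat{\cal F}_\kappa$ with the same degree.

In $\hat{\cal F}_\kappa$ the quadratic gradient terms carry a factor $\kappa$, the matter terms carry a factor $\kappa^{-n}$, and $j=0$. Put $V=-\hat\nu$. Substituting $v=\sqrt\kappa\,\hat v$ and using $(\phi)$, we find as $\kappa\to0$
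\[
4\pi\kappa^{-n}\epsilon\to c_n(V-\hat a)_+^n,\qquad\kappa^{-n}p\to0,\qquad\kappa^{-n}p_3\to0,
\]
uniformly on bounded sets, with a constant $c_n>0$. Hence the family $\hat{\cal F}_\kappa$ extends to $\kappa=0$ as a homotopy of compact perturbations of the identity. The map $\hat{\cal F}_0$ is the identity in $\hat\beta,\hat\omega,\hat\xi$, and its remaining equations are
\begin{equation}\label{newt}
V=\Gamma_3\bigl[c_n\chi\,(V-\hat a)_+^n\bigr],\qquad\sup V=1,
\end{equation}
where $\chi$ is the indicator function of $B_{\hat D}(0)$.

\begin{lemma}\label{lane}
For $\hat D$ large, $\hat{\cal F}_0$ has exactly one zero. It is a Lane-Emden solution which does not depend on $\hat D$, it satisfies $\sup_{|x|\ge\hat D}V<\hat a$, and its index is $\pm1$.
\end{lemma}
{\bf Proof.} We use moving planes in integral form, as in \cite{CLO}. Let $g$ be the source in (\ref{newt}). It is non-zero, and its center of mass is the origin. For a unit vector $e$ and $t>0$, let $x^t$ be the reflection of $x$ in the plane $\{x\cdot e=t\}$. On $\Sigma_t=\{x\cdot e>t\}$,
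\[
V(x)-V(x^t)=\int_{\Sigma_t}K_t(x,y)\,\bigl(g(y)-g(y^t)\bigr)\,dy,\qquad0<K_t\le\frac1{4\pi|x-y|}.
\]
Let $w_t(x)=(V(x)-V(x^t))_+$ on $\Sigma_t$. Since $|y^t|\le|y|$, we have $g(y)-g(y^t)\le C\chi(y)w_t(y)$. Therefore
\begin{equation}\label{mp}
\sup w_t\le C\,\bigl|\{w_t>0\}\cap B_{\hat D}(0)\bigr|^{2/3}\sup w_t .
\end{equation}
In particular $w_t=0$ for $t\ge\hat D$. Let $t_0$ be the infimum of those $t>0$ beyond which all $w_t$ vanish, and suppose $t_0>0$. Then $g(y)\le g(y^{t_0})$ on $\Sigma_{t_0}$. Equality cannot hold identically, because the center of mass is not on the plane. So $V(x)<V(x^{t_0})$ on $\Sigma_{t_0}$, and the measure in (\ref{mp}) tends to zero as $t\nearrow t_0$. This contradicts the choice of $t_0$. Hence $V$ is radial and non-increasing.

In $B_{\hat D}(0)$ the function $V-\hat a$ solves the Lane-Emden equation of index $n\in\,]1,3[$ with central value $y=1-\hat a>0$. The first zero of that solution is a constant times $y^{(1-n)/2}$. If this zero were at least $\hat D$, we would have $\hat D^2y^{n-1}\le C$ and $1=V(0)\le C\hat D^2y^n\le Cy$, with $C$ independent of $\hat D$. This is impossible for large $\hat D$. So the cut-off has no effect. By scaling, $\hat a/y$ is a fixed positive number, which determines the solution.

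For the index we replace $(V-\hat a)_+$ in (\ref{newt}) by $(\tau V-\hat a)_+$ with $\tau\in[0,1]$. All zeros satisfy $0<V\le1$ and $-C(\hat D)\le\hat a<1$, so they remain bounded. At $\tau=0$ the first equation reads $V=c_n(-\hat a)_+^n\,\Gamma_3\chi$. A linear homotopy, which does not change the zeros, inserts this into the second equation. The degree is then, up to sign, that of the scalar function $1-c_n(-\hat a)_+^n\sup\Gamma_3\chi$, which is $\pm1$. \prfe

\begin{lemma}\label{sph}
Spherical states exist for every redshift. For $\kappa_1>0$, the rescaled spherical states with $0<\kappa\le\kappa_1$, together with the zero of $\hat{\cal F}_0$, form a compact set ${\cal K}\subset{\cal X}\times]0,\infty[$.
\end{lemma}
{\bf Proof.} In terms of the area radius $r$, a spherical state is a solution of
\[
\vartheta'=-\frac{m+4\pi r^3p(\vartheta)}{r(r-2m)},\qquad m'=4\pi r^2\epsilon(\vartheta),\qquad\vartheta(0)=y>0,\quad m(0)=0 .
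\]
Since $\phi(\eta)\ge c\,\eta^k$ near $0$ with $k<3/2$, the function $\vartheta$ has a zero for every $y>0$ by \cite{RR}. This zero is simple, and beyond it the metric is the Schwarzschild metric.

If we divide $\vartheta$ by $y$ and $r$ by $y^{(1-n)/2}$, the system depends continuously on $y\ge0$, and for $y=0$ it is the Lane-Emden equation. So the rescaled solution, its radius, its mass, and $a/y$ depend continuously on $y\ge0$. Since $\kappa=y+a$, the ratio $\kappa/y$ is continuous and at least one. Hence $\kappa$ takes all positive values, and $\{y\ge0\mid\kappa\le\kappa_1\}$ is compact. The passage to isotropic coordinates is a quadrature and is explicit in the exterior, so the dependence on $y$ is continuous in ${\cal X}$. \prfe

We can now complete Step 4. Let $\kappa_1=\ln(1+Z)$. Choose $\hat D$ and $C_*$ so large that Lemma~\ref{lane} holds and that ${\cal K}$ lies in the bounded open set
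\[
{\cal O}=\Bigl\{(\hat u,\hat a)\ \Big|\ \|\hat u\|+|\hat a|<C_*,\ \inf_{|x|\ge\hat D}\hat\nu>-\hat a\Bigr\}.
\]
For $0<\kappa\le\kappa_1$, the zeros of $\hat{\cal F}_\kappa$ in $\overline{\cal O}$ are exactly the spherical states with this value of $\kappa$, by Lemmas~\ref{zeros} and~\ref{static}. For $\kappa=0$ the only zero is the one in Lemma~\ref{lane}. All these zeros belong to ${\cal K}\subset{\cal O}$, so none lies on $\partial{\cal O}$. Therefore
\[
\deg(\hat{\cal F}_{\kappa_1},{\cal O},0)=\deg(\hat{\cal F}_0,{\cal O},0)=\pm1 .
\]
This establishes Step 4, and Theorems~\ref{main} and~\ref{intro} are proved. \prfe

\begin{thebibliography}{99}
\bibitem{AA} Ames, E., Andr\'easson, H., Stationary solutions of the axially symmetric Einstein-Vlasov system: present status and open problems. arXiv:2310.00776.
\bibitem{AAL1} Ames, E., Andr\'easson, H., Logg, A., On axisymmetric and stationary solutions of the self-gravitating Vlasov system. {\em Class. Quantum Grav.} {\bf 33}, 155008 (2016).
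\bibitem{AAL2} Ames, E., Andr\'easson, H., Logg, A., Cosmic string and black hole limits of toroidal Vlasov bodies in general relativity. {\em Phys. Rev. D} {\bf 99}, 024012 (2019).
\bibitem{AKR1} Andr\'easson, H., Kunze, M., Rein, G., Existence of axially symmetric static solutions of the Einstein-Vlasov system. {\em Commun. Math. Phys.} {\bf 308}, 23--47 (2011).
\bibitem{AKR2} Andr\'easson, H., Kunze, M., Rein, G., Rotating, stationary, axially symmetric spacetimes with collisionless matter. {\em Commun. Math. Phys.} {\bf 329}, 787--808 (2014); arXiv:1212.5028.
\bibitem{BW} Bach, R., Weyl, H., Neue L\"osungen der Einsteinschen Gravitationsgleichungen. {\em Math. Z.} {\bf 13}, 134--145 (1922).
\bibitem{Bard} Bardeen, J., Rapidly rotating stars, disks, and black holes. In {\em Black Holes / Les Astres Occlus}, Gordon and Breach (1973).
\bibitem{BGSM} Bonazzola, S., Gourgoulhon, E., Salgado, M., Marck, J.-A., Axisymmetric rotating relativistic bodies: a new numerical approach for ``exact'' solutions. {\em Astron. Astrophys.} {\bf 278}, 421--443 (1993).
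\bibitem{CLO} Chen, W., Li, C., Ou, B., Classification of solutions for an integral equation. {\em Commun. Pure Appl. Math.} {\bf 59}, 330--343 (2006).
\bibitem{CST} Cook, G., Shapiro, S., Teukolsky, S., Spin-up of a rapidly rotating star by angular momentum loss: effects of general relativity. {\em Astrophys. J.} {\bf 398}, 203--223 (1992).
\bibitem{Dei} Deimling, K., {\em Nonlinear Functional Analysis}. Springer (1985).
\bibitem{GT} Gilbarg, D., Trudinger, N., {\em Elliptic Partial Differential Equations of Second Order}, 2nd ed. Springer (1983).
\bibitem{HT} Harada, T., Thaller, M., Uniqueness of static, isotropic low-pressure solutions of the Einstein-Vlasov system. arXiv:1806.10539.
\bibitem{Hei} Heilig, U., On the existence of rotating stars in general relativity. {\em Commun. Math. Phys.} {\bf 166}, 457--493 (1995).
\bibitem{Jab} Jabiri, F.~E., Stationary axisymmetric Einstein-Vlasov bifurcations of the Kerr spacetime. arXiv preprint (2022).
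\bibitem{LSW} Littman, W., Stampacchia, G., Weinberger, H., Regular points for elliptic equations with discontinuous coefficients. {\em Ann. Scuola Norm. Sup. Pisa} {\bf 17}, 43--77 (1963).
\bibitem{Mak} Makino, T., On slowly rotating axisymmetric solutions of the Einstein-Euler equations. arXiv:1705.07392.
\bibitem{M} Masood-ul-Alam, A.~K.~M., Proof that static stellar models are spherical. {\em Gen. Relativ. Gravit.} {\bf 39}, 55--85 (2007).
\bibitem{RR} Ramming, T., Rein, G., Spherically symmetric equilibria for self-gravitating kinetic or fluid models in the non-relativistic and relativistic case---A simple proof for finite extension. {\em SIAM J. Math. Anal.} {\bf 45}, 900--914 (2013).
\bibitem{SC} Saloff-Coste, L., {\em Aspects of Sobolev-Type Inequalities}. Cambridge University Press (2002).
\bibitem{SW1} Strauss, W., Wu, Y., Rapidly rotating stars. {\em Commun. Math. Phys.} {\bf 368}, 701--721 (2019).
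\bibitem{SW2} Strauss, W., Wu, Y., Global continuation of a Vlasov model of rotating galaxies. {\em Kinet. Relat. Models} {\bf 16} (2023).
\bibitem{St} Sturm, K.-T., Analysis on local Dirichlet spaces III. The parabolic Harnack inequality. {\em J. Math. Pures Appl.} {\bf 75}, 273--297 (1996).
\bibitem{Th} Thaller, M., Rotating clouds of charged Vlasov matter in general relativity. {\em Class. Quantum Grav.} {\bf 37}, 035008 (2020).
\bibitem{Why} Whyburn, G.~T., {\em Topological Analysis}. Princeton University Press (1958).
\end{thebibliography}

\end{document}
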